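\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\snap}[1]{\langle #1\rangle}

\title{A $1.77$-Approximation for Steiner Forest:\\ a Lossy Reduction to Steiner Tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Network design asks for a cheap subgraph that meets given connectivity demands. In the \emph{Steiner Forest} problem, each demand is a pair of vertices to be joined by a path. The primal-dual $2$-approximation [Agrawal et al.'95] was improved only recently, first to $2-10^{-11}$ [Ahmadi et al.'25] and then to $1.994$ [Gupta and Traub'25]. Much better ratios are known for the special case of Steiner tree.

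We close a large part of this gap with a randomized polynomial-time algorithm of expected ratio $\frac{13}{8}+\frac12\ln\frac43+\eps<1.77$. Our plan resembles work on connectivity augmentation [Byrka et al.'19]: reduce to Steiner tree at the price of an additive term, and analyze a Steiner tree algorithm so that this term is paid only once. This needs a marking scheme suited to our instances, and a way to search over components of unbounded size. When the additive term is too large, we show that a step of iterative randomized rounding lowers the optimum by enough to pay for itself.
\end{abstract}

\section{Introduction}

A central task in network design is to connect prescribed sites as cheaply as possible. In \emph{Steiner Forest} we are given an undirected graph $G=(V,E)$, edge costs $c\geq0$, and a set $D$ of vertex pairs. We seek a cheapest $F\subseteq E$ that contains a path between the two ends of every pair. We write $\opt$ for its cost. If all pairs share a vertex, this is the \emph{Steiner tree} problem.

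For Steiner tree, a long line of work, including \cite{Z96,RZ05}, led to a $(\ln4+\eps)$-approximation \cite{BGRS13}. Those algorithms rely on the solution being connected, whereas the partition of an optimal Steiner forest into components is unknown. The factor $2$ of Agrawal, Klein and Ravi \cite{AKR95} and of Goemans and Williamson \cite{GW95} stood for three decades. Ahmadi, Gholami, Hajiaghayi, Jabbarzade and Mahdavi \cite{AGHJM25} lowered it to $2-10^{-11}$. Gupta and Traub \cite{GT25} simplified their approach and obtained $1.994$, the best ratio we know of. It remained open whether the ratio can be brought substantially below $2$.

\subsection{Our Results and Techniques}

We answer this question affirmatively.

\begin{theorem}\label{thm:main}
For every constant $\eps>0$, a randomized polynomial-time algorithm computes a Steiner forest of expected cost at most $\left(\frac{13}{8}+\frac12\ln\frac43+\eps\right)\opt<(1.7689+\eps)\,\opt$.
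\end{theorem}

\begin{corollary}
Steiner Forest can be approximated within $1.77$ in polynomial time, with probability at least $1-2^{-|V|}$.
\end{corollary}
\begin{proof}
Take $\eps=10^{-4}$. By Markov's inequality a run succeeds with constant probability. Return the best of $O(|V|)$ independent runs.
\end{proof}

Our approach parallels an idea of Byrka, Grandoni and Jabal Ameli \cite{BGJ19}. Their reduction from connectivity augmentation to Steiner tree adds a large term to the optimum, which makes a black-box application useless. They look inside the iterative randomized rounding algorithm of \cite{BGRS13} and tailor its marking scheme to their instances. In the resulting bound, the added term is not multiplied by the approximation ratio.

Steiner Forest has a lossy reduction of the same kind (Section~\ref{sec:reduction}). The primal-dual algorithm gives every pair a \emph{deadline}. Any family of trees that covers the terminals can be completed to a feasible solution if each tree pays a \emph{fee} of twice its largest deadline. The fee plays the role of an edge to an artificial root, and the fees of an optimal solution can be as large as $\opt$. The Steiner tree algorithm that we look inside is the loss-contracting algorithm of Robins and Zelikovsky \cite{RZ05}. We adapt it so that fees are paid only once (Section~\ref{sec:marking}). To handle large fees, we sample a small tree from an LP solution, contract it, and bound the decrease of the optimum, in the manner of \cite{BGRS13,BGJ19} (Section~\ref{sec:closing}).

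The closest algorithms are those of \cite{AGHJM25,GT25}. From them we take the division into two cases, and the idea of directly connecting \emph{autarkic} moats, that is, moats whose unsatisfied demands run only among themselves. The use of a relative greedy algorithm to improve moat growing is from \cite{GT25}. The gain in the ratio has three sources.
\begin{enumerate}\itemsep0pt
\item An optimal component can contain terminals with very different deadlines. Then components of constant size, as in \cite{BD97}, do not capture its value. The analysis in \cite{GT25} extends the moats and modifies the optimum, at a considerable loss. We search over trees of any size, one scale at a time, and lose only $\eps$.
\item Loss contraction needs each branching vertex to be tied to a terminal. Here that terminal must also stay active for long enough. We give a marking with this property that uses at most half of the cost.
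\item Autarkic pairs and triples are chosen in \cite{GT25} by dynamic programming. We allow any constant number of moats and drop the autarky requirement. Since we sample only one tree at a time, we never have to solve the resulting packing problem integrally.
\end{enumerate}
The exponent of our running time is a very large function of $1/\eps$. The guarantee is relative to $\opt$, and we claim no bound on an integrality gap.

\subsection{Related Work}

It is NP-hard to approximate Steiner tree, and hence Steiner Forest, within $96/95$ \cite{CC08}. Planar instances admit an approximation scheme \cite{BHM11}. In general graphs, factor $2$ also follows from iterative rounding \cite{J01}, and larger constants from greedy algorithms \cite{GK15} and local search \cite{G18}. A bidirected relaxation for Steiner Forest is studied in \cite{BGT25}. Moat growing with prescribed activity times comes from work on cost sharing \cite{GKPR07,KLSZ08}.

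\section{Steiner Tree and Steiner Forest}\label{sec:prelim}

This section recalls moat growing (Section~\ref{sec:moats}) and sets up the reduction (Section~\ref{sec:reduction}). We may assume that $G$ is connected, that costs are positive integers, that $D\neq\emptyset$, and that each pair has distinct ends. In particular $\opt\geq1$. We assume that $1/\eps$ is a multiple of $4$. The notation $O(\eps)$ hides absolute constants only. A vertex set $S$ \emph{separates} a pair, and an edge \emph{leaves} $S$, if exactly one of the two ends lies in $S$.

\subsection{Moat Growing with Deadlines}\label{sec:moats}

Suppose that every pair $p$ has a deadline $t_p$. Call $p$ \emph{open} at time $t$ if $t<t_p$. Given costs $c'\geq0$, consider the following process. Every vertex $v$ has a radius $\rho_v$, initially $0$. The \emph{moats} are the connected components of the graph on $V$ formed by the edges $uv$ with $\rho_u+\rho_v\geq c'(uv)$. A moat is \emph{active} if it contains an end of an open pair. The radii in active moats grow at unit speed, and all other radii stay fixed. Moats only merge as time passes.

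The algorithm of \cite{AKR95,GW95} is this process with costs $c$, where $t_p$ is the first time at which the ends of $p$ share a moat. We call it the \emph{base run}, and we keep its deadlines fixed from now on. In the base run, the active moats are exactly those that separate a pair. Let $n(t)$ be their number at time $t$, and let $n'(t)$ be the number of active moats under costs $c'$. The following facts are standard; we prove them in Appendix~\ref{app:moats}.

\begin{lemma}\label{lem:moats}
Let $0\leq c''\leq c'\leq c$.
\begin{enumerate}\itemsep0pt
\item[(a)] In the process for $c'$, the number of active moats that an edge $e$ leaves, integrated over time, is at most $c'(e)$.
\item[(b)] At every time, each moat for $c'$ is contained in a moat for $c''$.
\item[(c)] A feasible forest $F$ with $c'(F)\leq2\int_0^\infty n'(t)\,dt$ can be computed in polynomial time.
\end{enumerate}
\end{lemma}

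Fix an optimal forest $F^*$. The letter $Q$ always denotes a component of $F^*$ with at least one edge. A pair \emph{belongs} to the component that contains its ends. At least one edge of $F^*$ leaves each active moat of the base run. We call the moat \emph{pure} if exactly one does, and \emph{impure} otherwise. Put
\[
y=\int_0^\infty n(t)\,dt,\qquad \xi=\opt-y,
\]
and let $y_{\rm imp}$ be the integral of the number of impure moats. Summing Lemma~\ref{lem:moats}(a) over $F^*$ gives $y+y_{\rm imp}\leq\opt$, that is,
\begin{equation}\label{eq:impure}
y_{\rm imp}\leq\xi .
\end{equation}
Let $M_Q(t)$ be the set of moats of the base run that contain an end of an open pair of $Q$, and let $m_Q(t)=|M_Q(t)|$. The function $m_Q$ is nonincreasing and never equals $1$. Some edge of $Q$ leaves each moat in $M_Q(t)$, so
\begin{equation}\label{eq:mQ}
\int_0^\infty m_Q(t)\,dt\leq c(Q).
\end{equation}

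\subsection{A Reduction to Steiner Tree}\label{sec:reduction}

Choose trees that cover all ends of pairs, and lower the cost of their edges to $0$. Each tree then accounts for at most one active moat, and only until its largest deadline. By Lemma~\ref{lem:moats}(c), we can complete the trees to a solution by paying twice that deadline per tree. This is a Steiner tree problem with an artificial root, except that the price of a root edge depends on the tree it serves. By \eqref{eq:mQ} the root edges of $F^*$ cost at most $\opt$, and this is tight for a single pair. So even an exact algorithm for the new problem would only guarantee ratio $2$.

We need a slightly sharper version, in which components that share a moat also share their fee. View the nonempty sets $M_Q(t)$ as hyperedges on the active moats of the base run. We call the connected components of this hypergraph \emph{groups}, and write $g(t)$ for their number. Every group has at least two moats.

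It is convenient to observe the process only at the times $\tau_j=\frac{\eps}{|V|}(1+\eps)^j$, for $j\geq0$. Polynomially many of them precede the last deadline. Let $\tau_{-1}=\tau_0/(1+\eps)$ and $\delta_j=\tau_{j+1}-\tau_j$. For a function $f$ let $\snap f=\sum_{j\geq0}\delta_jf(\tau_j)$. Since $\delta_j=(1+\eps)\delta_{j-1}$, every nonincreasing $f\geq0$ satisfies
\begin{equation}\label{eq:snap}
\int_0^\infty f(t)\,dt-\tau_0f(0)\;\leq\;\snap f\;\leq\;(1+\eps)\int_0^\infty f(t)\,dt .
\end{equation}
We define the \emph{potential} of costs $c'\leq c$ and the \emph{fee} of $F^*$ as
\[
\Phi(c')=2\snap{n'},\qquad \varphi=2\snap g .
\]
By \eqref{eq:snap}, $\Phi(c)\leq2(1+\eps)y$, and the forest of Lemma~\ref{lem:moats}(c) has $c'(F)\leq\Phi(c')+2\eps$.

To find edges whose purchase lowers the potential, we use the following graph.

\begin{definition}
For costs $c'\leq c$ and a number $\theta$, the graph $H(c',\theta)$ has edge lengths $\ell$ and vertex prizes $\pi$. It contains $G$, whose vertices have prize $0$ and whose \emph{real} edges have length $\theta c'(e)$. For every $j\geq0$ and every moat $S$ that is active at time $\tau_j$ under $c'$, it also has a \emph{moat node} of \emph{level} $j$ and prize $2\tau_{j+1}$. This node is joined, by edges of length $2\tau_j$, to all vertices of $S$ that are ends of pairs open at time $\tau_j$.
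\end{definition}

For a tree or vertex set $Y$, let $\pi^-(Y)$ be its total prize minus its largest prize. Call a tree \emph{profitable} if $\pi^-(Y)>\ell(Y)$. The next lemma takes the place of the usual enumeration of constant-size components. Its proof is independent of the rest of the paper and appears in Appendix~\ref{app:search}.

\begin{lemma}\label{lem:search}
For every constant $\eta>0$ there is a polynomial-time algorithm with the following behavior. Given a connected graph with nonnegative rational lengths and prizes, it either returns a profitable tree, or correctly reports that $\pi^-(Y)\leq\ell(Y)+\eta\,\pi(Y)$ for all trees $Y$.
\end{lemma}

\section{An Improved Steiner Forest Approximation Algorithm}\label{sec:algorithm}

The algorithm computes two solutions and returns the cheaper one. The first, $F_1$, is obtained by lowering the potential (Section~\ref{sec:marking}). For the second, $F_2$, we buy one random tree, contract it, and call the algorithm recursively (Section~\ref{sec:closing}). Section~\ref{sec:analysis} shows that one of the two is good enough.

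\subsection{A Marking Scheme for Deadlines}\label{sec:marking}

Let $Y$ be a profitable tree in $H(c',\theta)$. After pruning, all its leaves are moat nodes. List its moat nodes as $v_1,v_2,\ldots$ in order of nonincreasing level. Let $P_1$ consist of $v_1$ alone. For $i\geq2$, let $P_i$ be the path in $Y$ from $v_i$ to $P_1\cup\dots\cup P_{i-1}$; it may have no edges. The \emph{parent} of $P_i$ is the earliest path that contains the last vertex of $P_i$.

Color the paths with two colors so that each path differs from its parent. \emph{Mark} the color class whose real edges have the smaller total $c'$-cost. We buy only the set $\Lambda$ of real edges on marked paths.

\begin{lemma}\label{lem:marking}
Let $\theta\geq1+\eps$, and let $c''$ arise from $c'$ by lowering the cost of the edges in $\Lambda$ to $0$. Then $\Phi(c')-\Phi(c'')>(2\theta-1-2\eps)\,c'(\Lambda)$.
\end{lemma}
\begin{proof}
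Let $C$ be the $c'$-cost of the real edges of $Y$, so that $C\geq2c'(\Lambda)$. Let $J$ be the highest level in $Y$ and $N_j$ the number of nodes of level $j$ in $Y$. Let $x_j$ be the sum of $\deg_Y(v)-1$ over these nodes, and let $x_{>j}=\sum_{i>j}x_i$. Since $Y$ is profitable,
\begin{equation}\label{eq:net}
\theta C<\sum_{j\leq J}\bigl(2\tau_{j+1}N_j-2\tau_j(N_j+x_j)\bigr)-2\tau_{J+1}
\leq2\sum_{j\leq J}\delta_j\,(N_j-1-x_{>j}).
\end{equation}
The last step uses $\sum_{j<i}\delta_j\leq\tau_i$ for all $i$.

Call the moats for $c'$ \emph{old} and the moats for $c''$ \emph{new}. At time $\tau_j$, the $N_j$ old moats represented in $Y$ lie in some number $N'_j$ of new moats. Every new active moat contains an old active moat, by Lemma~\ref{lem:moats}(b). Hence
\begin{equation}\label{eq:drop}
\Phi(c')-\Phi(c'')\geq2\sum_{j\leq J}\delta_j\,(N_j-N'_j).
\end{equation}
Let $\chi(t)$ count the pairs $(e,S)$ such that $S$ is a new active moat at time $t$ and $e$ is a real edge of $Y$ that leaves $S$. We claim that
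\begin{equation}\label{eq:cross}
2(N'_j-1-x_{>j})\leq\chi(t)\qquad\text{for all }0\leq j\leq J\text{ and }t\in[\tau_{j-1},\tau_j).
\end{equation}
Fix $j$ and $t$, and call a moat node \emph{high} if its level is at least $j$. Let $Y_j$ be the subtree spanned by the high nodes. It is the union of their paths $P_i$. If it is a single node, then $N'_j\leq1$ and \eqref{eq:cross} is trivial. Otherwise, deleting the high nodes splits $Y_j$ into \emph{pieces}. A \emph{port} is a vertex adjacent in $Y_j$ to a high node. Ports are ends of open pairs, so they lie in active moats at time $t$. Every leaf of a piece is a port. For a piece $W$, let $\mu_W\geq1$ be the number of new moats at time $t$ that contain a port of $W$.

Deleting only the nodes of level above $j$ splits $Y_j$ into at most $1+x_{>j}$ subtrees. Each of them consists of pieces glued together at nodes of level $j$. All neighbors of such a node lie in one new moat at time $\tau_j$, and the ports of a piece $W$ lie in at most $\mu_W$ new moats at that time. As each subtree is connected, we get
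\[
N'_j\leq1+x_{>j}+\sum_W(\mu_W-1).
\]

It remains to show that a piece $W$ contributes at least $2(\mu_W-1)$ to $\chi(t)$. A moat node in $W$ has level below $j$, so its neighbors lie in one new moat at time $t$. We regard the node as part of that moat. Then only unmarked real edges of $W$ can leave a moat.

Consider a node $u$ of degree at least $3$ in $W$. It is an inner node of the earliest path $P_h$ that contains it. It is also the last vertex of a later path $P_i\subseteq Y_j$. So $P_h$ is the parent of $P_i$, and one of the two is marked. Follow the marked one from $u$ towards $v_h$ or $v_i$, and stop just before the first high node. This shows that $u$ lies in the same moat as a port of $W$.

Now split $W$ into paths at its ports and at its nodes of degree at least $3$. All ends of these paths lie in the $\mu_W$ moats that contain ports. Since $W$ is connected, at least $\mu_W-1$ of the paths join two different such moats. Each of these contributes at least $2$ to $\chi(t)$, which proves \eqref{eq:cross}.

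By Lemma~\ref{lem:moats}(a), $\int\chi(t)\,dt\leq C-c'(\Lambda)$. Together with \eqref{eq:cross}, this gives
\[
2\sum_{j\leq J}\delta_j(N'_j-1-x_{>j})\leq(1+\eps)(C-c'(\Lambda)).
\]
Combining this with \eqref{eq:net} and \eqref{eq:drop}, the potential drops by more than $(\theta-1-\eps)C+c'(\Lambda)$. The lemma follows from $C\geq2c'(\Lambda)$.
\end{proof}

If no profitable tree is found, then the potential is small. Note that the fee has coefficient $1$ in the next bound.

\begin{lemma}\label{lem:certificate}
If the algorithm of Lemma~\ref{lem:search} with $\eta=\eps^2$ returns no tree in $H(c',\theta)$, then $\Phi(c')\leq\theta\,\opt+\varphi+O(\eps)\,\opt$.
\end{lemma}
\begin{proof}
Define $M'_Q(t)$ and $m'_Q(t)\leq m_Q(t)$ as before, using the moats for $c'$. For every $j$ and every moat in $M'_Q(\tau_j)$, attach its moat node to $Q$ as a leaf. The resulting tree has total prize $2(1+1/\eps)\snap{m'_Q}$. By \eqref{eq:mQ} and \eqref{eq:snap}, this is $O(1/\eps)\,c(Q)$.

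The total prize exceeds the length of the added edges by $2\snap{m'_Q}$. The largest prize is at most $2\tau_0+2\snap{\min\{m'_Q,1\}}$. Writing $z^+=\max\{z,0\}$, the guarantee of Lemma~\ref{lem:search} therefore gives
\[
2\snap{(m'_Q-1)^+}\leq\theta\,c(Q)+2\tau_0+O(\eps)\,c(Q).
\]
The nonempty sets $M'_Q(t)$ cover all active moats for $c'$. By Lemma~\ref{lem:moats}(b), they form a hypergraph with at most $g(t)$ components. Hence $n'(t)\leq g(t)+\sum_Q(m'_Q(t)-1)^+$. Apply $2\snap{\cdot}$ to both sides, and use $\tau_0|V|=\eps\leq\eps\,\opt$.
\end{proof}

We can now describe $F_1$. Let $N=1/\eps$ and $\theta_i=\eps+\frac12(1+N/i)$. Start with $c'=c$ and run phases $i=3N/4,\ldots,N$. In phase $i$, as long as Lemma~\ref{lem:search} with $\eta=\eps^2$ returns a tree in $H(c',\theta_i)$, mark that tree and lower the costs of $\Lambda$ to $0$. After the last phase, let $F_1$ be the forest given by Lemma~\ref{lem:moats}(c).

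Every step strictly lowers the potential. It therefore lowers one of the polynomially many integers $n'(\tau_j)\leq|V|$, and it raises none of them. So the running time is polynomial.

\begin{lemma}\label{lem:first}
$c(F_1)\leq\frac32y+\frac14\varphi+\left(\frac18+\frac12\ln\frac43+O(\eps)\right)\opt$.
\end{lemma}
\begin{proof}
Let $\Phi_i$ be the potential after phase $i$. By Lemma~\ref{lem:marking}, the edges bought in phase $i$ cost at most $i/N$ times the decrease of the potential in that phase. The remaining edges of $F_1$ cost at most $\Phi_N+2\eps$. Summation by parts gives
\[
c(F_1)\leq\frac34\Phi(c)+\frac1N\sum_{i=3N/4}^{N-1}\Phi_i+2\eps .
\]
Now use $\Phi(c)\leq2(1+\eps)y$, Lemma~\ref{lem:certificate}, and $\frac1N\sum_{i=3N/4}^{N-1}\theta_i=\frac18+\frac12\ln\frac43+O(\eps)$.
\end{proof}

\subsection{Reducing the Optimum via Iterative Randomized Rounding}\label{sec:closing}

From here on, all moats are those of the base run. An \emph{event time} is time $0$ or a time at which moats merge. A \emph{slot} $a$ consists of an interval between consecutive event times and a moat that is active during this interval. We write $|a|$ for the length of the interval, and call $a$ pure if its moat is pure. Let $k=2^{2/\eps}$.

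\begin{definition}
A \emph{closing} $\sigma=(s,Z)$ consists of an event time $s$ and a nonempty set $Z$ of at most $k$ pairs of $D$. Its tree $X_\sigma$ is a cheapest tree containing all ends of pairs in $Z$. Regard the pairs in $Z$ as edges between the moats at time $s$. A pair is \emph{spanned} if the moats of its ends are connected in this graph. The closing \emph{covers} a slot if the interval of the slot starts at time $s$ or later, and every pair separated by its moat is spanned.
\end{definition}

There are polynomially many closings, and each $X_\sigma$ can be computed in polynomial time \cite{DW71}. Let $\opt_\sigma$ be the optimum after contracting $X_\sigma$.

\begin{lemma}\label{lem:savings}
The difference $\opt-\opt_\sigma$ is at least the total length of the pure slots covered by $\sigma$.
\end{lemma}
\begin{proof}
Let $\mathcal S$ be the set of moats of these slots, and let $E_0$ be the set of edges of $F^*$ that leave a moat of $\mathcal S$. By Lemma~\ref{lem:moats}(a), $c(E_0)$ is at least the total length of the slots. So it suffices to show that $(F^*\setminus E_0)\cup X_\sigma$ is feasible.

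Take $S\in\mathcal S$, and let $e$ be the only edge of $F^*$ that leaves it. A path in $F^*$ uses $e$ if and only if $S$ separates its ends. In particular, all pairs separated by $S$ belong to the component containing $e$. Also, $S$ is a union of moats at time $s$.

Let $\{u,u'\}$ be a pair whose path in its component $Q$ uses an edge of $E_0$. Then some $S\in\mathcal S$ separates this pair, so the pair is spanned. Thus there are pairs $\{a_1,b_1\},\ldots,\{a_r,b_r\}$ in $Z$ such that, at time $s$, the vertices $u$ and $a_1$ share a moat, so do $b_i$ and $a_{i+1}$ for each $i<r$, and so do $b_r$ and $u'$. The moat $S$ must separate one of these $r$ pairs, and that pair belongs to $Q$.

Let $i$ be the last index for which $\{a_i,b_i\}$ belongs to $Q$. Suppose that the path from $b_i$ to $u'$ in $Q$ uses an edge of $E_0$. The corresponding moat separates $b_i$ from $u'$, so it separates some $\{a_h,b_h\}$ with $h>i$. That pair then belongs to $Q$, a contradiction. Hence $F^*\setminus E_0$ connects $u'$ to $b_i$, which lies on $X_\sigma$. By symmetry it also connects $u$ to $X_\sigma$.
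\end{proof}

The algorithm does not know which slots are pure. It treats all slots alike, but counts each of them at most once. We solve the following LP, which has a variable $x_\sigma$ for each closing and a variable $z_{\sigma,a}$ for each slot $a$ covered by $\sigma$:
\[
\Pi=\max\Bigl\{\tfrac74\sum_{\sigma,a}|a|\,z_{\sigma,a}-\sum_\sigma c(X_\sigma)\,x_\sigma\;:\;
0\leq z_{\sigma,a}\leq x_\sigma,\quad x_\sigma\geq0,\quad\sum_\sigma z_{\sigma,a}\leq1\Bigr\}.
\]
If $\Pi=0$, the algorithm returns $F_1$. Otherwise it samples a closing $\sigma$ with probability proportional to $x_\sigma$, contracts $X_\sigma$, and discards the pairs whose ends now coincide. It solves the remaining instance recursively, starting with a new base run. The solution $F_2$ is the result together with $X_\sigma$. At least one pair disappears in each call, and an instance without pairs is trivial. So the total running time is polynomial.

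\begin{lemma}\label{lem:second}
If $\Pi>\frac74\xi$, then $E[c(X_\sigma)+\alpha\,\opt_\sigma]\leq\alpha\,\opt$ for every $\alpha\geq\frac74$.
\end{lemma}
\begin{proof}
The impure slots have total length $y_{\rm imp}$, so they contribute at most $\frac74y_{\rm imp}$ to the objective. By Lemma~\ref{lem:savings} and \eqref{eq:impure},
\[
\sum_\sigma x_\sigma\bigl(\tfrac74(\opt-\opt_\sigma)-c(X_\sigma)\bigr)\geq\Pi-\tfrac74y_{\rm imp}>0 .
\]
Since $\opt_\sigma\leq\opt$, we may replace $\frac74$ by $\alpha$ on the left. Dividing by $\sum_\sigma x_\sigma$ gives the claim.
\end{proof}

\subsection{Analysis of the Approximation Factor}\label{sec:analysis}

We are left with the case of a small LP value. We show that the fee is then small too.

\begin{lemma}\label{lem:fee}
If $\Pi\leq\frac74\xi$, then $\varphi\leq6\xi+O(\eps)\,\opt$.
\end{lemma}
\begin{proof}
We build a feasible LP solution with at most one closing per component $Q$. Consider the times $s_j=\eps\,c(Q)2^{-j}$ for $j=1,\ldots,2/\eps$. Since $m_Q$ is nonincreasing, \eqref{eq:mQ} gives $\sum_jm_Q(s_j)s_j/2\leq c(Q)$. Hence $m_Q(s_j)s_j\leq\eps\,c(Q)$ for some $j$. Let $s_Q$ be the last event time not exceeding this $s_j$. Then
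\begin{equation}\label{eq:sQ}
m_Q(s_Q)\leq k,\qquad m_Q(s_Q)\,s_Q\leq\eps\,c(Q),\qquad s_Q\leq\eps\,c(Q).
\end{equation}
The pairs of $Q$ that are open at time $s_Q$ form a graph on $M_Q(s_Q)$. Let $Z_Q$ be a spanning forest of this graph, and let $Q'$ be the subtree of $Q$ spanned by the ends of $Z_Q$. If $Z_Q$ is empty, so is $Q'$.

Assign each pure slot to the component whose edge leaves its moat. Let $A_Q$ be the total length of the slots of $Q$ that start at time $s_Q$ or later, and $b_Q$ the total length of its other slots. With $A=\sum_QA_Q$ and $b=\sum_Qb_Q$, we have $y=A+b+y_{\rm imp}$.

The moat of a slot counted in $A_Q$ separates only pairs of $Q$, and these are open at time $s_Q$. So $A_Q=0$ if $Z_Q$ is empty. Otherwise $(s_Q,Z_Q)$ is a closing that covers all these slots, and its tree costs at most $c(Q')$.

A pure moat that is left by an edge of $Q'$ contains a leaf of $Q'$. At any time there are thus at most $2m_Q(s_Q)$ such moats. Lemma~\ref{lem:moats}(a), applied to the edges of $Q$ outside $Q'$, together with \eqref{eq:sQ} gives
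\[
c(Q)-c(Q')\geq b_Q-2m_Q(s_Q)s_Q\geq b_Q-2\eps\,c(Q).
\]
Set $x_\sigma=1$ for the closings $\sigma=(s_Q,Z_Q)$, and $z_{\sigma,a}=1$ for the slots $a$ counted in $A_Q$. This solution is feasible. By \eqref{eq:impure} we have $\opt-b=A+y_{\rm imp}+\xi\leq A+2\xi$, and therefore
\[
\tfrac74\xi\geq\Pi\geq\tfrac74A-(\opt-b)-2\eps\,\opt\geq\tfrac34A-2\xi-2\eps\,\opt .
\]
It follows that $A\leq5\xi+3\eps\,\opt$.

It remains to compare $\varphi$ with $A$. Call $Q$ \emph{early} at time $t$ if $t<s_Q$. Let $h(t)$ be the number of early components, and let $n_0(t)$ be the number of moats that lie in $M_Q(t)$ for some early $Q$. At most $h(t)$ groups contain such a moat, and every other group has at least two moats. So
\[
2g(t)\leq2h(t)+n(t)-n_0(t).
\]
The functions $h$, $n$ and $n_0$ are nonincreasing. Moreover $\int h\leq\eps\,\opt$ by \eqref{eq:sQ}, and $\int n_0\geq b$. Applying \eqref{eq:snap} to each of the three functions yields
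\[
\varphi\leq y-b+O(\eps)\,\opt=A+y_{\rm imp}+O(\eps)\,\opt\leq6\xi+O(\eps)\,\opt.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\Pi\leq\frac74\xi$, then Lemmas~\ref{lem:first} and~\ref{lem:fee} give
\[
c(F_1)\leq\tfrac32(\opt-\xi)+\tfrac32\xi+\left(\tfrac18+\tfrac12\ln\tfrac43+O(\eps)\right)\opt\leq\alpha\,\opt,
\]
where $\alpha=\frac{13}8+\frac12\ln\frac43+C_0\eps$ for an absolute constant $C_0$. Note that $\alpha>\frac74$.

We show by induction on $|D|$ that the expected cost of the output is at most $\alpha\,\opt$. This is clear for $D=\emptyset$, and we have just proved it for $\Pi\leq\frac74\xi$. In the remaining case, the induction hypothesis and Lemma~\ref{lem:second} give
\[
E[c(F_2)]\leq E[c(X_\sigma)+\alpha\,\opt_\sigma]\leq\alpha\,\opt .
\]
Running the algorithm with a suitably smaller $\eps$ proves the theorem.
\end{proof}

\appendix

\section{Omitted Proofs from Section~\ref{sec:moats}}\label{app:moats}

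\begin{proof}[Proof of Lemma~\ref{lem:moats}]
(a) While $u$ and $v$ lie in different moats, $\rho_u+\rho_v$ is below $c'(uv)$. It grows at a rate equal to the number of active moats that $uv$ leaves. Once $u$ and $v$ share a moat, the edge leaves no moat.

(b) Both partitions are piecewise constant and right-continuous in time. So if the claim fails, there is a first time $t$ at which it does. Before $t$, every vertex that grows for $c'$ also grows for $c''$. At time $t$, every edge with $\rho_u+\rho_v\geq c'(uv)$ in the first process therefore has $\rho_u+\rho_v\geq c''(uv)$ in the second. Thus the claim holds at time $t$, a contradiction.

(c) Whenever two moats merge, record an edge that causes the merge. The recorded edges form a forest in which every moat induces a tree, and (a) holds with equality for each of them. By (b), the ends of a pair $p$ share a moat by time $t_p$. So the forest is feasible, and inactive moats separate no pair.

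Let $F$ be a minimal feasible subforest. Contracting the moats at time $t$ turns $F$ into a forest. By minimality, no inactive moat has degree $1$ in it. Hence the degrees of the active moats sum to at most $2n'(t)$. Integrating over $t$ bounds $c'(F)$.
\end{proof}

\section{Details on Finding a Profitable Tree}\label{app:search}

This appendix proves Lemma~\ref{lem:search}. We process the prizes in bands of increasing size. In each band we test all small trees. If none is profitable, we turn the prizes of the band into discounts on distances and move to the next band. The discounts are defined so that no prize is collected twice.

Note that $\pi^-$ does not decrease when we add vertices or raise prizes. We may therefore work in the complete graph with shortest-path lengths $d_1$, since a profitable tree there yields one in the input graph. Set
\[
q=\lceil2/\eta\rceil,\qquad L=\log_2\Gamma+6,\qquad K=3\Gamma^q,
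\]
where $\Gamma\geq2$ is a power of $2$ large enough that $9(L+1)/\Gamma\leq\eta/2$. We may assume $q\geq2$.

\subsection{The Search Procedure}

We first create gaps between the bands by shifting \cite{HM85}. For each residue modulo $q$, erase the prizes that lie in $[\Gamma^a,\Gamma^{a+1})$ for an integer $a$ with that residue, and run the procedure below. A tree that is profitable after erasing was profitable before. For any fixed tree $Y$, some residue erases at most $\eta\,\pi(Y)/2$ of its prize. So it suffices to prove the lemma with $\eta/2$ for the remaining prizes.

The remaining positive prizes fall into nonempty \emph{bands} $1,2,\ldots$ with upper ends $B_1<B_2<\cdots$. Prizes in band $i$ lie in $[B_i/\Gamma^{q-1},B_i)$, and prizes in later bands are at least $\Gamma B_i$. Let $\pi_i$ and $\pi_{\geq i}$ be the prizes restricted to band $i$ and to bands $i,i+1,\ldots$, respectively.

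In round $i$ we have lengths $d_i\geq0$ that satisfy the triangle inequality. We test every set $X$ of at most $K$ vertices. If $\pi_{\geq i}^-(X)$ exceeds the $d_i$-length of a minimum spanning tree on $X$, we stop.

Otherwise, for disjoint sets $W$ and $R\neq\emptyset$, let $d_i(W\mid R)$ be the length of a minimum spanning tree on $W\cup R$ after contracting $R$. For vertices $x$ and $x'$, define
\[
w_i(x,x')=\min_X\;\max_R\;\min_W\;\bigl(d_i(W\mid R)-\pi_i(W)\bigr).
\]
Here $X$ ranges over the sets of at most $K$ vertices that contain $x$ and $x'$. The set $R$ ranges over the subsets of $X$ that contain $x$ or $x'$. The set $W$ ranges over the subsets of $X\setminus R$ with $x,x'\in R\cup W$. One should think of $R$ as the part of $X$ that has already been collected.

The function $w_i$ is symmetric. Taking $R=X$ shows $w_i\geq0$, and taking $X=\{x,x'\}$ shows $w_i\leq d_i$. Let $d_{i+1}$ be the shortest-path lengths for $w_i$. All these numbers are integer combinations of input numbers and lie between $0$ and $\max d_1$. As $K$ is constant, the procedure runs in polynomial time.

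\begin{claim}\label{cl:expand}
Given a tree that is profitable for $(d_{i+1},\pi_{\geq i+1})$, one can compute a tree that is profitable for $(d_i,\pi_{\geq i})$.
\end{claim}
\begin{proof}
Replacing edges by shortest paths and removing cycles gives a tree $Y$ that is profitable for $(w_i,\pi_{\geq i+1})$. Root $Y$ anywhere, and grow a tree $Y'$ from the root by processing the edges of $Y$ top-down.

When we process $xx'$,  the upper end $x$ is already in $Y'$. Take the set $X$ that attains $w_i(x,x')$, and let $R=X\cap V(Y')$. Attach the best set $W$ for this $R$, at length $d_i(W\mid R)$. Now $x'$ is in $Y'$, and $d_i(Y')-\pi_i(Y')$ has grown by at most $w_i(x,x')$.

In the end, $Y'$ contains all vertices of $Y$ and $d_i(Y')-\pi_i(Y')\leq w_i(Y)$. Since $Y$ contains a prize of a later band,
\[
\pi^-_{\geq i}(Y')\geq\pi^-_{\geq i+1}(Y)+\pi_i(Y')>w_i(Y)+\pi_i(Y')\geq d_i(Y').\qedhere
\]
\end{proof}

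So if any test succeeds, repeated use of Claim~\ref{cl:expand} gives a profitable tree for $(d_1,\pi)$.

\subsection{Analysis when All Tests Fail}

Assume that no test succeeds, and fix a tree $Y$ with positive prize. Let $n_i$ be the number of its vertices with a prize in band $i$ or later, and let $I$ be the last band that it meets.

A \emph{model} for round $i\leq I$ is a tree $T$ of maximum degree $3$ with at most $2n_i$ nodes. Each node $u$ has an image $\bar u$ among the vertices, and each edge has a length $\ell(uv)\geq d_i(\bar u,\bar v)$. The leaves correspond one-to-one to the $n_i$ vertices above, and each leaf carries the prize of its vertex. Other nodes carry no prize. If $n_i=1$, the model is a single node.

There is a model for round $1$ of length at most $d_1(Y)$. To obtain it from $Y$, use edges of length $0$ to move the prizes to new leaves and to split vertices of high degree. Then delete leaves without a prize and suppress nodes of degree $2$.

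Consider a model $T$ for round $i$, rooted at a leaf. Write $B=B_i$, and let $p(u)$ be the prize of band $i$ carried by the node $u$. Give $u$ the weight $p(u)/(\Gamma B)+\Gamma^{-q}\leq1$. Going bottom-up, \emph{cut} the edge above a node whenever the part still hanging from that node has weight at least $1$. The resulting subtrees, which we call \emph{chunks}, have weight below $3$. So a chunk has at most $K$ nodes and $p$-prize at most $3\Gamma B$. The number of cuts is
\begin{equation}\label{eq:cuts}
\kappa_i\leq\frac{\pi_i(Y)}{\Gamma B}+\frac{2n_i}{\Gamma^q}.
\end{equation}
The image of any subtree $Z$ of a chunk was tested in round $i$. Hence
\begin{equation}\label{eq:poor}
p(Z)-\ell(Z)\leq\max_{u\in Z}p(u)\leq B .
\end{equation}

\begin{claim}\label{cl:robust}
If $Z$ is a subtree of a chunk and $x,x'$ are nodes of $Z$, then $w_i(\bar x,\bar x')\leq\ell(Z)-p(Z)+LB$.
\end{claim}
\begin{proof}
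Let $X$ be the image of $Z$, and consider any $R\subseteq X$, say with $\bar x\in R$. Call a node \emph{collected} if its image is in $R$. Root $Z$ at $x'$, and walk down from $x'$ until the first collected node $z$. At each step, look at the child subtrees that contain a collected node. Enter one with the smallest prize, and discard the others among them together with their parent edges. At the end, discard the prize of $z$ and everything below $z$.

What remains is a tree that contains $x'$ and whose only collected node is $z$. Let $W$ be the image of its other nodes. Then $d_i(W\mid R)-\pi_i(W)$ is at most $\ell(Z)-p(Z)$ plus the sum of $p(Z')-\ell(Z')$ over the discarded subtrees $Z'$. Here we count the subtree of $z$ as discarded.

By \eqref{eq:poor}, each term of this sum is at most $\min\{B,p(Z')\}$. A step discards at most one subtree, except that the step at $x'$ may discard two. After each step that discards something, the prize of the current subtree has at least halved. Hence the sum is at most
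\[
2B+\sum_{j\geq0}\min\{B,\,3\Gamma B/2^j\}\leq(\log_2\Gamma+6)B=LB.\qedhere
\]
\end{proof}

\begin{claim}\label{cl:model}
If $i<I$, there is a model $T'$ for round $i+1$ of length at most
$\ell(T)-\pi_i(Y)+(L+1)B(\kappa_i+2n_{i+1})$.
\end{claim}
\begin{proof}
Let $f(u)$ be the maximum of $p(Z)-\ell(Z)$ over the subtrees $Z$ of the chunk of $u$ whose top node is $u$. Then $0\leq f(u)\leq B$ by \eqref{eq:poor}. For an uncut edge $e$ from a node $v$ to its parent, define the discount $a(e)=\min\{f(v),\ell(e)\}$. Cut edges have discount $0$. We have
\begin{equation}\label{eq:flow}
f(u)=p(u)+\sum_v\bigl(f(v)-a(uv)\bigr),
\end{equation}
where $v$ ranges over the children of $u$ in its chunk. Summing \eqref{eq:flow} over all nodes shows that the total discount is at least $\pi_i(Y)-B(\kappa_i+1)$.

Let $P$ be a path inside a chunk, with ends $x$ and $x'$. Consider each node $u\in P$ and each child $v\notin P$ of $u$ in the chunk with $f(v)>\ell(uv)$. Add to $P$ the edge $uv$ and a subtree attaining $f(v)$, and call the result $Z$. Summing \eqref{eq:flow} over the nodes of $P$ gives $p(Z)-\ell(Z\setminus P)\geq a(P)$. So Claim~\ref{cl:robust} yields
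\[
w_i(\bar x,\bar x')\leq\ell(P)-a(P)+LB.
\]
For a cut edge $uv$ we simply use $w_i(\bar u,\bar v)\leq\ell(uv)$. A path $P$ of $T$ with $j$ cut edges has $j+1$ parts inside chunks. The images of its ends are therefore at $d_{i+1}$-distance at most $\ell(P)-a(P)+(j+1)LB$.

Take the subtree of $T$ spanned by the leaves with prizes in later bands, and suppress its nodes of degree $2$. Give each edge the bound just obtained for the path that it replaces. The result $T'$ is a model for round $i+1$. Since $a\leq\ell$ on every edge, its length is at most
\[
\ell(T)-\pi_i(Y)+B(\kappa_i+1)+LB(\kappa_i+2n_{i+1}).
\]
The claim follows because $n_{i+1}\geq1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:search}]
Apply Claim~\ref{cl:model} for $i=1,\ldots,I-1$, and let $T$ be the resulting model for round $I$. Summing the first inequality of \eqref{eq:poor} over its $\kappa_I+1$ chunks gives $\pi_I^-(Y)\leq\ell(T)+\kappa_IB_I$. With $n_{I+1}=0$, we obtain
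\[
\pi^-(Y)\leq d_1(Y)+(L+1)\sum_{i\leq I}B_i(\kappa_i+2n_{i+1}).
\]
The numbers $B_i$ grow at least by a factor $2$ from one band to the next. So a vertex $v$ contributes at most $2\pi(v)/\Gamma$ to $\sum_iB_in_{i+1}$, and at most $2\Gamma^{q-1}\pi(v)$ to $\sum_iB_in_i$. By \eqref{eq:cuts},
\[
\sum_{i\leq I}B_i(\kappa_i+2n_{i+1})\leq\left(\frac1\Gamma+\frac4\Gamma+\frac4\Gamma\right)\pi(Y).
\]
By the choice of $\Gamma$, this gives $\pi^-(Y)\leq d_1(Y)+\frac\eta2\pi(Y)$, as required.
\end{proof}

\end{document}
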